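# Differentiable functions on definable sets. Loss of differentiability in the paratangent criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bierstone, Milman and Pawłucki showed that a function on a compact subanalytic set $X$ has a $\mathcal C^p$ extension if it satisfies their paratangent criterion of a suitable order $q_X(p)$. We prove this for every closed set definable in a polynomially bounded o-minimal structure, and show that it fails in every other o-minimal structure. The proof rests on a converse of Taylor's theorem and needs no resolution of singularities. We also determine how fast $q_X$ can grow for compact subanalytic $X$. It grows linearly if $\dim X\le 3$, while in dimension $4$ it can exceed any prescribed function.

## 1. Introduction

Let $X\subset\mathbb R^n$ be closed. Whitney asked in 1934 how the values of $f:X\to\mathbb R$ decide whether $f$ has a $\mathcal C^p$ extension, and he settled the case $n=1$ [W]. Glaeser settled the case $p=1$ [Gl]. To attack the general problem, Bierstone, Milman and Pawłucki [BMP2] introduced a *paratangent bundle* $\tau^q(X)\subset X\times\mathcal P_q^*$ and a bundle $\nabla^qf\subset\tau^q(X)\times\mathbb R$. Here $\mathcal P_q$ is the space of polynomials of degree at most $q$. Both bundles are built from iterated limits of functionals supported at $k$ points, for a fixed $k\ge2$ (see Section 2).

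We say that $f$ satisfies the *$k$-point criterion of order $q$* if $\nabla^qf$ is the graph of a function on $\tau^q(X)$. Restrictions of $\mathcal C^q$ functions satisfy it, and it is weakest for $k=2$. The main theorem of [BMP2, Theorem 1.3] says that, on a compact subanalytic set, the two-point criterion of some order $q_X(p)$ implies $\mathcal C^p$ extendability. Its proof combines the uniformization theorem [BM] with the composite function theorem [BMP1], and gives no rate of growth for $q_X$. The authors conjectured that $q=p$ suffices when $k$ is large, and proposed sets definable in o-minimal structures as a natural setting.

Izumi [I] verified the conjecture for classical fractals, among other sets. Fefferman [F] then solved Whitney's problem for all closed sets, by a criterion which was recast in terms of a modified paratangent bundle in [BMP3]. His criterion compares jets at all pairs of points of a large cluster, whereas that of [BMP2] compares each point with a single base point. His theorem therefore does not tell us what the weaker criterion implies. The method of [BMP1] has been carried over to quasianalytic structures [BCM], where uniformization is still available. It is not available in general: a polynomially bounded o-minimal structure may define $x^{\sqrt2}$, and need not even have $\mathcal C^\infty$ cell decomposition [LGR].

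Our main result gives the exact range of the theorem of [BMP2] among o-minimal structures.

**Theorem 1.1.** *Fix an o-minimal expansion of the real field.*

(1) *Suppose that it is polynomially bounded, and let $X\subset\mathbb R^n$ be closed and definable. For every $p$ there exists $q\ge p$ such that every $f:X\to\mathbb R$ satisfying the two-point criterion of order $q$ extends to some $F\in\mathcal C^p(\mathbb R^n)$. If $\nabla_a^qf=0$ for all $a$ in a finite set $Z\subset X$, then $F$ can be taken $p$-flat on $Z$. A single $q$ serves for all members of a definable family of closed sets.*

(2) *Suppose that it is not polynomially bounded. Then some definable function on a compact curve in $\mathbb R^2$ satisfies the $k$-point criterion of order $q$ for all $k$ and $q$, but has no $\mathcal C^3$ extension.*

Let $q_X(p)$ denote the least $q$ in (1).

**Theorem 1.2.** (1) *If $X\subset\mathbb R^n$ is compact and subanalytic and $\dim X\le3$, then there is a constant $C$ such that $q_X(p)\le Cp$ for all $p\ge1$.*

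(2) *Let $\omega:\mathbb N\to\mathbb N$ be any function with $\omega(p)\ge p$. There is a compact subanalytic set $X\subset\mathbb R^6$ of dimension $4$ such that $q_X(p)>\omega(p)$ for all $p\ge4$. In fact, for each $p\ge4$, some function on $X$ with no $\mathcal C^p$ extension satisfies the $k$-point criterion of order $\omega(p)$ for all $k$.*

We deduce Theorem 1.1(1) from a statement in which no bundles appear. We write $u\lesssim v$ if $u\le Cv$, with $C$ independent of the variables so long as the points of $\mathbb R^n$ involved stay in a bounded set. The constant may depend on the functions, sets and orders of differentiability in question. Put
$$d_E=\min(1,\operatorname{dist}(\cdot,E)),\qquad d_\emptyset=1,\qquad X(a,t)=\{x\in X:|x-a|\le t\}.$$
Let $w_1,w_2,\ldots:X\to[1,\infty)$ be definable functions, not necessarily locally bounded. Let $\mathcal A^q$ be the space of functions $f:X\to\mathbb R$ such that, for $1\le j\le q$ and $a\in X$, there exist $P^j_a\in\mathcal P_j$ with
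$$|P^j_a|\lesssim w_j(a),\qquad |f(x)-P^j_a(x)|\lesssim w_j(a)|x-a|^j\quad (x\in X(a,1)).$$
This is a weighted form of the pointwise conditions of Calderón and Zygmund [CZ]. No compatibility between the polynomials at different points is assumed.

**Theorem 1.3.** *Suppose that the closed set $X$ and the $w_j$ are definable in a polynomially bounded o-minimal structure. For every $p$ there exists $q$ such that each $f\in\mathcal A^q$ has a $\mathcal C^p$ extension. If $Z\subset X$ is closed and $|f|\lesssim d_Z^q$, the extension can be taken $p$-flat on $Z$.*

Theorem 1.1 also extends [BMP2, Corollary 1.4].

**Corollary 1.4.** *A function on a closed set definable in a polynomially bounded o-minimal structure has a $\mathcal C^p$ extension for every $p$ if and only if it satisfies the two-point criterion of every order.*

Section 2 shows that the criterion implies $f\in\mathcal A^q$. Theorems 1.3 and 1.1(1) are proved in Section 3, Theorem 1.2(1) in Section 4, and the negative results in Section 5.

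## 2. Paratangent bundles and polynomial approximation

In this section, $X$ is any closed subset of $\mathbb R^n$ and $q\ge1$. We give $\mathcal P_q$ a Euclidean norm and $\mathcal P_q^*$ the dual norm. We write $\mathrm{ev}_a$ for evaluation at $a$ and $T^q_aF$ for the Taylor polynomial of $F$ at $a$.

Consider sequences $a_{ij}\to a$ in $X$ and $\xi_{ij}\in\mathcal P^*_q$, where $0\le i<k$ and $j\to\infty$, such that
$$\sum_i\xi_{ij}\to\xi,\qquad \sup_j|a_{ij}-a_{0j}|^{q-|\alpha|}\,\big|\xi_{ij}\big((x-a_{ij})^\alpha\big)\big|<\infty\quad(i\ge1,\ |\alpha|\le q).\tag{2.1}$$
(The bound for $i=0$ follows from the others.) If $F$ is $\mathcal C^q$ near $a$, Taylor's theorem gives
$$\sum_i\xi_{ij}(T^q_{a_{ij}}F)\to\xi(T^q_aF);\tag{2.2}$$
see [BMP2, Lemma 4.8].

**Definition 2.1.** A bundle $\Phi=(\Phi_a)_{a\in X}$ of linear subspaces of $\mathcal P_q^*\times\mathbb R$ is *stable* if (2.1), together with $(\xi_{ij},\lambda_{ij})\in\Phi_{a_{ij}}$ and $\sum_i\lambda_{ij}\to\lambda$, implies $(\xi,\lambda)\in\Phi_a$. The bundle $\nabla^qf$ is the smallest stable bundle containing $(\mathrm{ev}_a,f(a))$ over each $a$. The bundle $\tau^q(X)$ is defined in the same way, without the factor $\mathbb R$.

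These are the bundles of [BMP2, 4.12, 4.16 and 5.5], where they are reached by taking limits and linear spans finitely many times. In particular, $\tau^q(X)$ is definable if $X$ is.

**Lemma 2.2.** *The criterion holds if and only if no fibre of $\nabla^qf$ contains $(0,1)$. In that case, $|\lambda|\lesssim|\xi|$ for $(\xi,\lambda)\in\nabla^q_af$.*

*Proof.* Necessity is clear. Suppose that no fibre contains $(0,1)$. The inequality holds because a stable bundle is closed. Moreover, if (2.1) holds and $(\xi_{ij},\lambda_{ij})\in\nabla^q_{a_{ij}}f$, then $\sum_i\lambda_{ij}$ is bounded, since otherwise division by this sum would produce $(0,1)$ in the limit. So the projection of $\nabla^qf$ is stable, and hence equals $\tau^q(X)$. $\square$

Until Section 5 we take $k=2$. If $f$ satisfies the criterion of order $q$, put
$$H^q(a)=\{P\in\mathcal P_q:\ \xi(P)=\lambda\text{ for all }(\xi,\lambda)\in\nabla^q_af\}.$$
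This is a coset of $\tau^q_a(X)^\perp$, and $\nabla^q_af=0$ means that $0\in H^q(a)$. By Lemma 2.2, the element of least norm in $H^q(a)$ is locally bounded in $a$. We shall use two further facts.

(A) If $F\in\mathcal C^q(\mathbb R^n)$, then $f-F$ satisfies the criterion of order $q$, with cosets $H^q(a)-T^q_aF$; this follows from (2.2). Also, $f$ satisfies the criterion of each order $j\le q$, and $T^j_aH^q(a)\subset H^j(a)$ [BMP2, Remarks 4.19].

(B) Let $Y$ be a manifold or a closed box, and let $\varphi:Y\to\mathbb R^n$ be smooth, with $\varphi(Y)\subset X$. Then $f\circ\varphi\in\mathcal C^q(Y)$. At each $y\in Y$ it has the same $q$-jet as $P\circ\varphi$, for every $P\in H^q(\varphi(y))$ [BMP2, Theorems 4.18, 4.21 and 5.2].

For $a\ne b$, define a norm on $\mathcal P_q$ by
$$\|P\|_{a,b}=\max_{|\alpha|\le q}\frac{|D^\alpha P(b)|}{|a-b|^{q-|\alpha|}}.$$
Let $I^q_a$ be the space of $Q\in\mathcal P_q$ such that $|Q(x)|\le C|x-a|^q$ on $X(a,1)$ for some $C$. Let $w_q(a)$ be the least number $\ge1$ such that
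$$|Q(x)|\le w_q(a)\,|Q|\,|x-a|^q\qquad(Q\in I^q_a,\ x\in X(a,1)).\tag{2.3}$$
It is finite because $I_a^q$ has finite dimension, and $w_q$ is definable if $X$ is. The next lemma uses duality in the spirit of [BMP3].

**Lemma 2.3.** *Suppose that $f$ satisfies the criterion of order $q$.*

(1) *If $P\in H^q(a)$, then $\inf_{Q\in H^q(b)}\|P-Q\|_{a,b}\to0$ as $b\to a$. In particular, $f(b)-P(b)=o(|b-a|^q)$.*

(2) *$f\in\mathcal A^q$, for the weights defined by (2.3).*

*Proof.* (1) Let $V_b$ be the set of $(\xi,\lambda)\in\nabla^q_bf$ such that $\xi$ lies in the unit ball of the norm dual to $\|\cdot\|_{a,b}$. We claim that $\sup_{v\in V_b}\operatorname{dist}(v,\nabla^q_af)\to0$ as $b\to a$. Otherwise there are $b_j\to a$ and $v_j\in V_{b_j}$ whose orthogonal projections $v_j'$ on $\nabla^q_af$ satisfy $|v_j-v_j'|\ge\epsilon>0$. A subsequence of $(v_j-v_j')/|v_j-v_j'|$ tends to a unit vector orthogonal to $\nabla^q_af$. By stability, with $a_{0j}=a$ and $a_{1j}=b_j$, this vector lies in $\nabla_a^qf$, a contradiction.

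The linear form $\lambda-\xi(P)$ vanishes on $\nabla^q_af$, so its supremum on $V_b$ tends to $0$. By duality, this supremum is the infimum in (1).

(2) We first show that
$$|f(b)-\lambda|\lesssim|\mathrm{ev}_b-\xi|+|a-b|^q\qquad\big(a,b\in X,\ (\xi,\lambda)\in\nabla^q_af\big).\tag{2.4}$$
If not, there are convergent sequences $a_j,b_j$, elements $(\xi_j,\lambda_j)\in\nabla^q_{a_j}f$ and numbers $c_j$ such that
$$c_j(f(b_j)-\lambda_j)=1,\qquad c_j(\mathrm{ev}_{b_j}-\xi_j)\to0,\qquad c_j|a_j-b_j|^q\to0.$$
If $a_j$ and $b_j$ have the same limit, stability produces $(0,1)$. If not, then $c_j\to0$ and $c_j\xi_j\to0$, so $c_j(f(b_j)-\lambda_j)\to0$ by Lemma 2.2. Both cases are impossible.

Let $P_a$ be the element of least norm in $H^q(a)$, and let $\xi$ be the point of $\tau^q_a(X)$ nearest to $\mathrm{ev}_b$. By (1), $\tau^q_a(X)^\perp\subset I^q_a$. Hence
$$|\mathrm{ev}_b-\xi|=\sup\{|Q(b)|:Q\in\tau_a^q(X)^\perp,\ |Q|\le1\}\le w_q(a)|a-b|^q$$
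for $b\in X(a,1)$. Now (2.4), with $\lambda=\xi(P_a)$, gives $|f(b)-P_a(b)|\lesssim w_q(a)|a-b|^q$. By (A), the same argument applies to each order $j\le q$. $\square$

## 3. A converse of Taylor's theorem

Fix a polynomially bounded o-minimal structure and a closed definable set $X$. We use $\mathcal C^m$ cell decomposition and definable choice. We also use the following facts [DM, §4]: a nonzero definable germ at $0^+$ is asymptotic to $ct^\lambda$ for some $c\neq0$ and $\lambda\in\mathbb R$, and only finitely many exponents $\lambda$ occur in a definable family.

**Lemma 3.1** (Łojasiewicz inequality). *Let $B\subset A$ be closed definable sets, and let $M$ be a locally bounded definable function on $A\setminus B$. Then $|M|\lesssim d_B^{-N}$ for some $N$. In a definable family, $N$ can be taken constant.*

*Proof.* The function $R\mapsto\sup\{|M(a)|:|a|\le R,\ d_B(a)\ge1/R\}$ is finite and definable. Apply the facts above to it. $\square$

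The following inequality of Markov type takes the place of uniformization.

**Lemma 3.2.** *Let $a\in X$ and $1\le\mu\le s$. Let $J_a$ be the space of $P\in\mathcal P_s$ that are bounded on $X(a,1)$ by a multiple of $|x-a|^\mu$. There is a constant $K$ such that*
$$\operatorname{dist}(P,J_a)\le Kt^{-\mu}\sup_{X(a,t)}|P|\qquad(P\in\mathcal P_s,\ 0<t\le1),\tag{3.1}$$
$$|P(x)|\le K|P|\,|x-a|^\mu\qquad(P\in J_a,\ x\in X(a,1)).\tag{3.2}$$

*Proof.* Only (3.1) needs proof, and only for small $t$. For a definable arc $\gamma:(0,\epsilon)\to X$ with $|\gamma(t)-a|=t$, let $J_\gamma=\{P\in\mathcal P_s:P(\gamma(t))=O(t^\mu)\}$. Given $P$, we can choose $\gamma(t)$ definably so as to maximize $|P|$ on $X\cap\{|x-a|=t\}$, unless $a$ is isolated. Thus $J_a$ is the intersection of $\{P(a)=0\}$ with all the $J_\gamma$, and finitely many of these suffice. The distance to a finite intersection of subspaces is at most a constant times the sum of the distances to them. So it is enough to prove (3.1) with $J_\gamma$ in place of $J_a$.

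By elimination, $\mathcal P_s$ has a basis $(e_i)$ such that $e_i(\gamma(t))\sim t^{\lambda_i}$ for $i\le r$, with distinct $\lambda_i$, and $e_i\circ\gamma=0$ near $0$ for $i>r$. If $P=\sum c_ie_i$, then
$$P(\gamma(2^{-j}t))=\sum_{i\le r}\big(2^{-j\lambda_i}+o(1)\big)\,c_it^{\lambda_i},\qquad j=0,\dots,r-1.$$
The Vandermonde matrix $(2^{-j\lambda_i})$ is invertible, so $|c_i|t^{\lambda_i}\le C\sup_{X(a,t)}|P|$ for small $t$. Since $J_\gamma$ is defined by the vanishing of those $c_i$ with $\lambda_i<\mu$, the estimate follows. $\square$

The next lemma is a cutoff near a stratum, of the kind used in [KP]. Given closed sets $A,E$, an open ball $W$, and numbers $\sigma\ge1$ and $0<c<1/10$, consider the tube
$$\Omega=\{x\in W:\ d_A(x)<c\,d_E(x)^\sigma\}.\tag{3.3}$$

**Lemma 3.3.** *Let $m\ge1$, $G\in\mathcal C^m(\Omega)$ and $f:X\to\mathbb R$. Suppose that*
$$|D^\alpha G|\lesssim d_E^{\sigma m+1}\ \ (|\alpha|\le m),\qquad|f|\lesssim d_E^{\sigma m},\qquad|f-G|\lesssim d_A^m\ \text{ on }X\cap\Omega.$$
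*Then there exists $F\in\mathcal C^m(W)$, $m$-flat on $E$, such that $|f-F|\lesssim d_{A\cup E}^m$ on $X\cap W$.*

*Proof.* Let $\tilde d_A,\tilde d_E$ be regularized versions of $d_A,d_E$ [S, Ch. VI]. Outside $E$, put $\chi=\eta(C\tilde d_A/\tilde d_E^{\,\sigma})$, where $\eta$ is a bump function equal to $1$ near $0$ and $C$ is large. Then the support of $\chi$ in $W\setminus E$ lies in $\Omega$, we have $|D^\alpha\chi|\lesssim d_E^{-\sigma|\alpha|}$, and $d_E^\sigma\lesssim d_A$ wherever $\chi\neq1$.

Let $F=\chi G$, extended by zero. Then $|D^\alpha F|\lesssim d_E^{m-|\alpha|+1}$ outside $E$, so $F$ is $\mathcal C^m$ and $m$-flat on $E$, and $|f-F|\lesssim d_E^m$. The identity $f-F=\chi(f-G)+(1-\chi)f$ gives $|f-F|\lesssim d_A^m$. $\square$

As in [BMP1], we make $f$ flat on sets of increasing dimension. The inductive step is the following.

**Proposition 3.4.** *Let $A\subset X$ be nonempty, closed and definable, and let $m\ge1$. There are a closed definable set $B\subset A$ with $\dim B<\dim A$, and an integer $l\ge m$, with the following property. If $E\supset B$ is closed, $f\in\mathcal A^l$ and $|f|\lesssim d_E^l$, then there exists $F\in\mathcal C^m(\mathbb R^n)$, $m$-flat on $E$, such that $|f-F|\lesssim d^m_{A\cup E}$ on $X$.*

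*Proof.* Put $\mu=m+1$ and $s=2\mu$. Let $\pi_a$ be the orthogonal projection of $\mathcal P_s$ with kernel $J_a$. Let $K(a)$ be the least number $\ge w_s(a)$ satisfying (3.1) and (3.2). Both are definable in $a$.

Let $S$ be the set of points near which $A$ is a $\mathcal C^{\mu+1}$ submanifold of dimension $\dim A$ on which $\pi$ and $K$ are $\mathcal C^\mu$. Then $B=A\setminus S$ is closed, definable and of smaller dimension. Let $U$ be the largest open set on which the nearest point map $\nu$ to $A$ is single-valued, of class $\mathcal C^\mu$, and takes values in $S$. It is a definable neighbourhood of $S$.

For $a\in S$ put $r(a)=\frac12d_{\mathbb R^n\setminus U}(a)$. Apply Lemma 3.1 to $1/r(a)$ and to the suprema, over the ball with centre $a$ and radius $r(a)$, of
$$K\circ\nu,\qquad|D\nu|,\qquad|D^\alpha(\pi\circ\nu)|\quad(|\alpha|\le\mu).\tag{3.4}$$
Let $N\ge1$ be a common integer exponent, and set
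$$N_1=(\mu+2)N,\qquad L=2Nm+1,\qquad l=2\big(2N+L+m(N_1+L)\big).$$

By a partition of unity, it suffices to construct $F$ on a given ball $W$. Take $\Omega$ as in (3.3), with $\sigma=N$ and $c$ small. For $x\in\Omega$ write $\delta=d_E(x)$. Then the ball $B_x$ with centre $x$ and radius $c\delta^N$ lies in $U$, and the quantities (3.4) are $\lesssim\delta^{-N}$ on it. With $P_a=P^s_a$, define on $U$
$$h(x)=\pi_{\nu(x)}P_{\nu(x)}\in\mathcal P_s,\qquad G(x)=h(x)(x).$$

*The map $h$ is $\mathcal C^m$ on $\Omega$.* Let $x\in\Omega$, $y\in B_x$, $a=\nu(x)$ and $b=\nu(y)$. Comparing $P_a$ and $P_b$ with $f$, we get $|P_a-P_b|\lesssim\delta^{-N}|a-b|^{2\mu}$ on $X(b,|a-b|)$. By (3.1),
$$|h(y)-\pi_bP_a|\lesssim\delta^{-2N}|a-b|^\mu\lesssim\delta^{-N_1}|x-y|^\mu.$$
The map $y\mapsto\pi_{\nu(y)}P_a$ has derivatives $\lesssim\delta^{-2N}$ up to order $\mu$. So its Taylor polynomial $R_x$ of order $m$ at $x$ satisfies
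$$|h(y)-R_x(y)|\lesssim\delta^{-N_1}|x-y|^{m+1}\qquad(y\in B_x).\tag{3.5}$$
This estimate is locally uniform in $x\in\Omega$. Comparing $R_x$ and $R_y$ on a ball of radius $|x-y|$ shows that $(R_x)$ is a Whitney field on $\Omega$. Hence $h$ is $\mathcal C^m$ and $T^m_xh=R_x$.

*The derivatives of $h$ are small.* Let $t=\delta^{l/(2\mu)}\le\delta$. On $X(b,t)$ we have $|P_b|\lesssim\delta^l+\delta^{-N}t^{2\mu}\lesssim\delta^{l-N}$. By (3.1), $|h|\lesssim\delta^{l/2-2N}$ on $B_x$. Use this and (3.5) to bound $R_x$ on the ball with centre $x$ and radius $\rho=c\delta^{N_1+L}$. We obtain
$$|D^\alpha h(x)|\lesssim\rho^{-m}\big(\delta^{l/2-2N}+\delta^{-N_1}\rho^{m+1}\big)\lesssim\delta^L\qquad(|\alpha|\le m).$$
Consequently $|D^\alpha G(x)|\lesssim\delta^L$.

*The function $G$ approximates $f$.* Let $x\in X\cap\Omega$ and $a=\nu(x)$. Since $P_a-\pi_aP_a\in J_a$, (3.2) gives
$$|f(x)-G(x)|\le|f(x)-P_a(x)|+|(P_a-\pi_aP_a)(x)|\lesssim\delta^{-2N}d_A(x)^{m+1}.$$
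We also have $|f(x)-G(x)|\lesssim\delta^{2Nm}$. Use the first bound when $d_A(x)\le\delta^{2N}$ and the second otherwise. This gives $|f-G|\lesssim d_A^m$, and Lemma 3.3 applies. $\square$

*Proof of Theorem 1.3.* We prove the following for closed definable $A\subset X$, by induction on $\dim A$. For every $m\ge1$ there exists $q\geq m$ such that, if $Z$ is closed, $f\in\mathcal A^q$ and $|f|\lesssim d_Z^q$, then $|f-F|\lesssim d^m_{A\cup Z}$ for some $F\in\mathcal C^m(\mathbb R^n)$ which is $m$-flat on $Z$.

For $A=\emptyset$, take $F=0$. Otherwise take $B$ and $l$ from Proposition 3.4. The inductive hypothesis for $B$ and $l$ provides $q$ and a function $F_1\in\mathcal C^l(\mathbb R^n)$. Then $f-F_1\in\mathcal A^l$, and the proposition applies to $f-F_1$ with $E=B\cup Z$. Add the resulting function to $F_1$.

For $A=X$ the conclusion is that $F|X=f$. The case $Z=\emptyset$ is included, because elements of $\mathcal A^q$ are locally bounded. $\square$

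*Proof of Theorem 1.1(1).* By Lemma 2.3, $f\in\mathcal A^q$ and $|f|\lesssim d_Z^q$, so Theorem 1.3 applies.

Suppose that $X$ and $A$ vary in definable families. Then so do the weights (2.3), the set $B$ and the functions (3.4). Thus $N$, and with it $l$, can be taken constant. Since the induction has at most $n+1$ steps, $q$ can be taken constant. $\square$

## 4. Subanalytic sets of dimension at most three

In this section, definable means globally subanalytic, $X$ is compact, and the ball $W$ in (3.3) contains all points within distance $1$ of $X$. In Proposition 3.4, both $B$ and $N$ depend on $m$. This is the obstacle to a linear bound noted in [BCM, §6]. We overcome it when $A$ has dimension or codimension at most one.

**Lemma 4.1.** *Let $B\subset A$ be compact definable sets, and let $\theta$ be definable and analytic on an open neighbourhood of $A\setminus B$. There exist $c,N>0$ such that, for all $a\in A\setminus B$ and all $\alpha$, the function $\theta$ is defined and satisfies*
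$$|D^\alpha\theta|\le C_\alpha\, d_B(a)^{-N(1+|\alpha|)}$$
*on the ball with centre $a$ and radius $c\,d_B(a)^N$.*

*Proof.* By Kaiser's theorem [K], $\theta$ has a definable holomorphic extension to an open complex neighbourhood of its domain. Apply Lemma 3.1 to the reciprocal of the distance from $a$ to the complement of each domain, and to the maximum of the extension on a ball of half that radius (at most $1$). Then use Cauchy's estimates. $\square$

We also use the classical interpolation inequality in the following form.

(I) If $|u|\lesssim\epsilon\le1$ on a box of unit size, and the derivatives of $u$ of order $s$ are $\lesssim1$, then those of order at most $s/2$ are $\lesssim\epsilon^{1/2}$.

### Dimension at most one

**Proposition 4.2.** *Let $A\subset X$ be closed and definable, with $\dim A\le1$. There is an integer $\kappa$ with the following property, for all $m\ge1$. If $f$ satisfies the criterion of order $q=\kappa m$, and $0\in H^q(a)$ for all $a$ in a finite set $Z$, then $|f-F|\lesssim d^m_{A\cup Z}$ for some $F\in\mathcal C^m(\mathbb R^n)$ which is $m$-flat on $Z$.*

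*Proof.* Write $X=\varphi(M)$, with $M$ a compact analytic manifold and $\varphi$ analytic [BM, Theorem 0.1]. By the Łojasiewicz inequality and the finiteness of exponents in families, there are an integer $e\geq1$ and a definable function $K\geq1$ such that $\operatorname{dist}(y,\varphi^{-1}(a))^e\le K(a)|\varphi(y)-a|$. Put $\mu=2em$. By (B) and Taylor's theorem on $M$,
$$|f(x)-P(x)|\lesssim(1+|P|)\,K(a)^{2m}|x-a|^{2m}\qquad(P\in H^\mu(a),\ x\in X).\tag{4.1}$$

Choose a finite set $B\subset A$ such that $K$ is continuous on $A\setminus B$ and each component of $A\setminus B$ is the graph of an analytic map with bounded derivative over an open interval of a coordinate axis. We use that coordinate as a parameter. The nearest point map $\nu$ to $A$ is analytic near $A\setminus B$. By Lemmas 3.1 and 4.1, there are $c$ and an integer $N\geq1$, independent of $m$, such that
$$K\circ\nu\lesssim d_E^{-N},\qquad|D^\alpha\nu|\lesssim d_E^{-N|\alpha|}$$
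on the tube (3.3) with $\sigma=N$, for every closed $E\supset B$. Set $\kappa=2e+6N+4$.

Now fix $m$. Let $\pi_a$ be the orthogonal projection of $\mathcal P_\mu$ with kernel $\tau^\mu_a(X)^\perp$. Choose a finite set $E$, with $B\cup Z\subset E\subset X$, such that $\pi$ is analytic on $A\setminus E$. Since $\pi$ and the parametrizations are bounded, their Puiseux expansions show that their $j$th derivatives are $\lesssim d_E^{-j}$. Subtracting from $f$ a smooth function that is $q$-flat on $Z$, we may assume that $0\in H^q(a)$ for all $a\in E$. Then $|f|\lesssim d_E^q$.

Let $h(a)$ be the element of least norm in $H^\mu(a)$. It is bounded, and $\pi_aH^\mu(a)=\{h(a)\}$. By Lemma 2.3(1) and (A), for every $P\in H^q(a)$,
$$h(b)=\pi_bT^\mu_bP+o(|b-a|^{q-\mu})\qquad(b\to a).\tag{4.2}$$
Taking $a\in E$ and $P=0$, we get $|h|\lesssim d_E^{q-\mu}$. Taking $a\in A\setminus E$ and $P$ of least norm, we see that $h$ has a Peano derivative of order $2m$ at every point of $A\setminus E$, and that this derivative is $\lesssim d_E^{-2m}$.

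By Oliver's theorem [O], a Peano derivative which exists and is bounded on an interval is an ordinary derivative. So we can apply (I), after rescaling intervals of length comparable to $d_E$. This gives
$$|h^{(j)}|\lesssim d_E^{(q-\mu)/2-j}=d_E^{(3N+2)m-j}\qquad(j\le m).$$
Hence $G(x)=h(\nu(x))(x)$ satisfies $|D^\alpha G|\lesssim d_E^{(2N+1)m}$ on $\Omega$, for $|\alpha|\le m$. On $X\cap\Omega$ we therefore have $|f-G|\lesssim d_E^{2Nm}$, while (4.1) gives $|f-G|\lesssim d_E^{-2Nm}d_A^{2m}$. The geometric mean of these bounds is $d_A^m$, and Lemma 3.3 applies. $\square$

### Codimension at most one

We need Puiseux's theorem with parameters, in the following form ([P1]; definability of the extension follows from the preparation theorem [LR]). Let $\gamma(a,t)$ be bounded and definable, for $a$ in a definable analytic manifold and $0<t<\epsilon(a)$. After removing a closed definable nowhere dense set of parameters $a$ and decreasing $\epsilon$, the function $\gamma(a,t^e)$ extends, for some integer $e\geq1$, to a definable analytic function on $\{|t|<\epsilon(a)\}$.

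**Proposition 4.3.** *Let $A\subset X$ be nonempty, closed and definable, with $\dim A\ge\dim X-1$. There are a closed definable set $B\subset A$ with $\dim B<\dim A$, and an integer $\kappa$, with the following property, for all $m\ge1$. If $E\supset B$ is closed, $f$ satisfies the criterion of order $q=\kappa m$, and $|f|\lesssim d_E^q$, then $|f-F|\lesssim d^m_{A\cup E}$ for some $F\in\mathcal C^m(\mathbb R^n)$ which is $m$-flat on $E$.*

*Proof.* Choose $B$ so that $S=A\setminus B$ is an analytic manifold of dimension $\dim A$. Let $\nu$ be the nearest point map, on a definable neighbourhood of $S$ where it is analytic. After enlarging $B$, the fibres $X\cap\nu^{-1}(a)$ have dimension at most one.

Apply cell decomposition and Puiseux's theorem, enlarging $B$ again. Over each component of $S$, we get a continuous definable $\epsilon>0$ and definable analytic maps $\Gamma_1,\dots,\Gamma_r$ on $\{|t|<\epsilon(a)\}$ such that:

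- $|\Gamma_i(a,t)-a|=t^e$ for $t\ge0$;
- the points $\Gamma_i(a,t)$, $0<t<\epsilon(a)$, are exactly the $x\in X$ with $\nu(x)=a$ and $0<|x-a|<\epsilon(a)^e$.

We can use the same $e$ for all components. Their inverse images under $\nu$ are disjoint and open, so we treat one component at a time. Put also $\Gamma_0(a,t)=a$.

*A formula for the coefficients.* Suppose that $r\ge1$. Let $\mathcal O$ be the integral domain of definable analytic functions on the component, and $\mathbb K$ its field of fractions. For a polynomial $P$, let $[P]$ be the $r$-tuple of Taylor series in $t$ of the functions $P(\Gamma_i(a,t))$, $1\le i\le r$. With $s=t^{2e}$, we have $[P]\in\mathcal O[[t]]^r=\mathcal O[[s]]^{2er}$.

Since $\mathbb K[[s]]$ is a discrete valuation ring, the $\mathbb K[[s]]$-module generated by all the $[P]$ is free, and has a finite basis $([b_j])$ with each $b_j$ a monomial. Write a nonzero maximal minor of the matrix with columns $[b_j]$ as $s^\iota\Delta$, where $\Delta$ has constant term $\Delta_0\ne0$. By Cramer's rule there is a matrix $\Lambda$, whose entries are zero or cofactors, such that for every polynomial $P$,
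$$[P]=\sum_j\lambda_j[b_j],\qquad(\lambda_j)=s^{-\iota}\Delta^{-1}\Lambda[P].\tag{4.3}$$
The $\lambda_j$ are power series in $s$ with coefficients in $\mathcal O[1/\Delta_0]$. Add the zeros of $\Delta_0$ to $B$. Then (4.3) can be evaluated at every remaining point $a$. This fixes $B$, independently of $m$.

*Estimates.* Apply Lemma 4.1 to $1/(\Delta_0\circ\nu)$ and to the maps $\tilde\Gamma_i(x,t)=\Gamma_i(\nu(x),t)$, $0\le i\le r$. We obtain $N$, and a tube (3.3) with $\sigma=Ne$, with the following property. For $x\in\Omega$ and $\delta=d_E(x)$, the $\tilde\Gamma_i$ are defined on a cube centred at $(x,0)$, of side comparable to $\delta^N$, which contains $(x,d_A(x)^{1/e})$. On this cube their derivatives of order $j$ are $\lesssim\delta^{-Nj}$.

There is also an $N'$ such that the coefficient of $s^j$ in $\Delta^{-1}\Lambda$, composed with $\nu$, has derivatives of order $i$ that are $\lesssim\delta^{-N'(1+i+j)}$, for all $i,j$. Indeed, bounds of this form hold for the entries of the $[b_j]$. They are preserved, with a larger $N'$, by finitely many sums and products and by division by $s^\iota$. They pass to
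$$\Delta^{-1}=\Delta_0^{-1}\sum_{h\ge0}(1-\Delta/\Delta_0)^h$$
because only the terms with $h\le j$ contribute to $s^j$.

By (B), $g_i=f\circ\tilde\Gamma_i$ is $\mathcal C^q$ on the half $t\ge0$ of the cube. Since the cosets $H^q$ have bounded representatives, the derivatives of $g_i$ of order $q$ are $\lesssim\delta^{-Nq}$. Also $|g_i|\lesssim\delta^q$. Rescaling and using (I), we get
$$|D^\beta g_i|\lesssim\delta^{q/2-N|\beta|}\qquad(|\beta|\le q/2).\tag{4.4}$$

*Construction of $G$.* If $r=0$, take $G=f\circ\nu=g_0$. It equals $f$ on $X\cap\Omega$, and by (4.4), Lemma 3.3 applies when $\kappa$ is large.

Suppose that $r\ge1$, and take $\kappa$ so large that $q/2\ge2e(m+\iota)+m$. Then $[f]$ is defined modulo $s^{m+\iota}$. For $0\le h<m$, let $\lambda_{jh}(a)$ be the coefficient of $s^{h+\iota}$ in the $j$th component of $\Delta^{-1}\Lambda[f]$. Put
$$R_a(y)=\sum_{j,h}\lambda_{jh}(a)\,|y-a|^{2h}\,b_j(y),\qquad G(x)=R_{\nu(x)}(x).$$
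For fixed $a$ and $P\in H^q(a)$, (B) gives $[f]\equiv[P]$ modulo $s^{m+\iota}$. By (4.3), $[R_a]\equiv[f]$ modulo $s^m$. Thus $u(t)=(f-R_a)(\Gamma_i(a,t))$ vanishes to order at least $em$ at $t=0$.

Let $a=\nu(x)$. By the estimates above, there is a constant $C_0$, independent of $m$ and $q$, such that
$$|D^\alpha G(x)|\lesssim\delta^{q/2-C_0m}\ \ (|\alpha|\le m),\qquad|u^{(em)}(t)|\lesssim\delta^{q/2-C_0m}\ \ (0\le t\le d_A(x)^{1/e}).$$
Take $\kappa\ge2(C_0+\sigma+1)$. Every $x\in X\cap\Omega$ is of the form $\Gamma_i(a,t)$ with $t^e=d_A(x)$, so $|f(x)-G(x)|\lesssim t^{em}=d_A(x)^m$. Now Lemma 3.3 applies. $\square$

*Proof of Theorem 1.2(1).* Apply Proposition 4.3 to $A=X$. If the resulting set $B$ has dimension $2$, apply it again to that set. We arrive at a set of dimension at most one, to which Proposition 4.2 applies. Let $C$ be the product of the two or three constants $\kappa$, and suppose that $f$ satisfies the criterion of order $Cp$.

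Subtract from $f$ the function given by Proposition 4.2. Then subtract those given by Proposition 4.3, in order of increasing dimension, each time with $E=B\cup Z$. By (A), each difference satisfies the criterion of the order needed for the next step. The last difference vanishes on $X$, and all the functions subtracted are $\mathcal C^p$ and $p$-flat on $Z$. $\square$

## 5. Functions that satisfy the criterion but do not extend

From now on, $k\ge2$ is arbitrary. Let $\Sigma\subset X$ be closed, and suppose that $f=0$ on $\Sigma$. For $a\in\Sigma$, put $\mathcal J(a)=\{0\}$. For $a\in X\setminus\Sigma$, let $\mathcal J(a)$ be the set of $T^q_aF$, where $F$ is $\mathcal C^q$ and agrees with $f$ on $X$ near $a$.

**Lemma 5.1.** *Suppose that there are $P_a\in\mathcal J(a)$, $a\in X$, such that $P_a\to0$ as $a$ tends to a point of $\Sigma$, and*
$$\inf_{Q\in\mathcal J(b)}\|P_a-Q\|_{a,b}\to0$$
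*as $a\ne b$ tend to a common point of $\Sigma$. Then $f$ satisfies the $k$-point criterion of order $q$.*

*Proof.* Let $\Phi_a=\{(\xi,\lambda):\xi(P)=\lambda\text{ for all }P\in\mathcal J(a)\}$. This space contains $(\mathrm{ev}_a,f(a))$ but not $(0,1)$. By Lemma 2.2, it suffices to show that $\Phi$ is stable.

At $a\notin\Sigma$ this follows from (2.2). At $a\in\Sigma$, take sequences as in Definition 2.1. By hypothesis and (2.1), there are $Q_{ij}\in\mathcal J(a_{ij})$ with $\xi_{ij}(Q_{ij}-P_{a_{0j}})\to0$; we take $Q_{ij}=P_{a_{0j}}$ when $a_{ij}=a_{0j}$. Then
$$\sum_i\lambda_{ij}=\Big(\sum_i\xi_{ij}\Big)(P_{a_{0j}})+\sum_i\xi_{ij}(Q_{ij}-P_{a_{0j}})\to0.$$
So the limit is $(\xi,0)$, which belongs to $\Phi_a$. $\square$

### Two pairs of tangent curves

We use one of the following two triples of functions of $x\in[0,1/3]$:

(i) $\varepsilon=e^{-1/x}$, $\ r=e^{-2/x}$, $\ s=e^{-1/x^2}$, extended by zero for $x\le0$;

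(ii) $\varepsilon=x^{q+1}$, $\ r=x^{q+2}$, $\ s=r^{q+1}$.

In both cases $s\le r/2$. Put
$$(g_1,g_2,g_3,g_4)=(0,\,s,\,r,\,r+s),\qquad\ell_i=y-g_i(x),\qquad\psi=\ell_1\ell_2\ell_3\ell_4,$$
and let $Y=\{(x,y):\psi=0,\ 0\le x\le1/3\}$. Define $G=(\varepsilon/r)\,\ell_1\ell_2\ell_3$ for $x>0$, and $G=0$ for $x=0$. The third divided difference of $G(x,\cdot)$ at the points $g_i(x)$ is $\varepsilon/r$, which is unbounded as $x\to0$. Therefore
$$\text{no }\mathcal C^3\text{ function agrees with }G\text{ on }Y\cap\{x>0\}\text{ near the origin.}\tag{5.1}$$

**Lemma 5.2.** *In each of the following situations, $f$ satisfies the $k$-point criterion of order $q$.*

(i) *With the first triple: $X=Y$ and $f=G$, for any $q$.*

(ii) *With the second triple: $X\subset[0,1/3]\times\mathbb R^{n-1}$ is compact, $(x,y)$ are the first two coordinates, and $f=GU$, where $U,V\in\mathcal C^q(\mathbb R^n)$ satisfy $\psi U=x^NV$ on $X$. Here $N$ is a sufficiently large integer depending only on $q$.*

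*Proof.* Let $\Sigma=X\cap\{x=0\}$. Put $G_1=G_2=0$, $\ G_3=G_4=\varepsilon y(y-r)$, and
$$G_{ij}(x,y)=G_i(x,y)+(G-G_i)(x,g_j(x)).$$
Then $G_{ij}=G$ on the curve $\ell_j=0$. The difference $G_{ij}-G_i$ equals $\varepsilon s(r+s)$ if $i\le2$ and $j=4$, equals $\varepsilon s(r-s)$ if $i\ge3$ and $j=2$, and vanishes otherwise. So its derivatives of order at most $q$ are $O(r^{q+1})$, and it is nonzero only if $|g_i-g_j|\ge r/2$.

In case (i), put $F_{ij}=G_{ij}$. In case (ii), take a smooth function $\eta$ which vanishes near $0$ and equals $1$ outside $[-1/5,1/5]$, and put
$$F_{ij}=G_{ij}U+\rho_{ij}V,\qquad\rho_{ij}=x^N\,\frac{G-G_{ij}}{\psi}\prod_{h\ne j}\eta(\ell_h/s)\quad(x>0),$$
with $\rho_{ij}=0$ for $x\le0$. Since $x(G-G_{ij})/\ell_j$ is a polynomial, $\rho_{ij}$ is smooth for $x>0$. For large $N$, its derivatives of order at most $q$ are $O(s^{q+1})$ on bounded sets. In particular, $\rho_{ij}$ is $\mathcal C^q$.

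In both cases, $F_{ij}$ is $\mathcal C^q$ and $q$-flat on $\Sigma$. Moreover, $F_{ij}=f$ on $X$ near each point of
$$W_j=\{x>0:\ |\ell_h|\ge s/4\text{ for all }h\ne j\}.$$
In case (ii), this holds because $x^N\rho_{ij}V=\rho_{ij}\psi U=x^N(G-G_{ij})U$ there.

Given $a\in X$, choose $i$ minimizing $|\ell_i(a)|$. Then $a\in\Sigma\cup W_i$, so $P_a=T^q_aF_{ii}$ belongs to $\mathcal J(a)$, and $P_a\to0$ as $a$ approaches $\Sigma$. We check the remaining hypothesis of Lemma 5.1. If $b\in\Sigma\cup W_i$, take $Q=T^q_bF_{ii}$ and use Taylor's theorem.

Otherwise $|\ell_j(b)|<s/4$ for some $j\ne i$, where functions of $x$ are evaluated at $b$. Then $b\in W_j$, and we take $Q=T^q_bF_{ij}$. The Lipschitz function $|\ell_i|-|\ell_j|$ is at most $0$ at $a$ and at least $|g_i-g_j|/2$ at $b$. Hence $s\lesssim|a-b|$, and also $r\lesssim|a-b|$ if $G_{ij}\ne G_i$. The derivatives of $F_{ij}-F_{ii}$ of order at most $q$ at $b$ are therefore $O(|a-b|^{q+1})$. Together with Taylor's theorem for $F_{ii}$, this gives $\|P_a-Q\|_{a,b}\to0$. $\square$

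*Proof of Theorem 1.1(2).* An o-minimal expansion of the real field which is not polynomially bounded defines the exponential function [M]. Apply Lemma 5.2(i) and (5.1). $\square$

### Subanalytic sets with arbitrary loss

We now build one subanalytic set that contains infinitely many of the curves $Y$, in such a way that a $\mathcal C^p$ extension is constrained along the $p$th of them. The series used are modelled on the examples of Gabrielov [Ga] and Pawłucki [P2] concerning relations among analytic functions.

*Proof of Theorem 1.2(2).* Write $u=(x,y)$. For $j\ge1$, take the data of case (ii) with $q=\omega(j)$, and translate them so that the origin moves to $u_j=(0,1/j)$. Denote the results by $\psi_j$, $Y_j$, $G^{(j)}$ and $N_j$. Since $\psi_i(0,y)=(y-1/i)^4$, we have $\psi_i(u_j)\ne0$ for $i\ne j$. In particular, $\psi_i$ has only finitely many zeros on $Y_j$.

Let $\Psi_i=c_i\psi_1\cdots\psi_i$, where the $c_i>0$ decrease so fast that the series
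$$\theta(u,w)=\sum_{i\ge1}\Psi_i(u)w^i,\qquad\theta_j(u,w)=\sum_{i\ge j}\frac{\Psi_i(u)}{\psi_j(u)}\,w^i\quad(j\ge1)$$
all define holomorphic functions bounded by $1$ on the polydisc of radius $2$. Put $\zeta_j=x^{N_j}t^j\theta_j$ and
$$\varphi(u,t,w)=\Big(u,\ t,\ tw,\ t\theta(u,w),\ \sum_{j\ge1}\zeta_j\Big).$$
This map is analytic near the box $0\le x,t\le1/3$, $|y|\le3/2$, $0\le w\le1$. Let $X\subset\mathbb R^6$ be the image of the box. It is compact, subanalytic and of dimension $4$. Denote the coordinates of $\mathbb R^6$ by $(u,v,z)$, where $v=(v_1,v_2,v_3)$. The polynomials
$$V_j=v_1^{j-1}v_3-\sum_{i<j}\Psi_i(u)\,v_1^{j-i}v_2^i$$
satisfy $V_j\circ\varphi=t^j\psi_j\theta_j$, so that
$$\psi_j\zeta_j=x^{N_j}\,V_j\circ\varphi.\tag{5.2}$$

Fix $p\ge4$, and let $q=\omega(p)$. We claim that, for $u$ in a neighbourhood $O$ of $u_p$,
$$\sum_{j\ne p}\zeta_j=\Xi\circ\varphi,\qquad\text{where }\Xi=\Xi(u,v)\in\mathcal C^q(O\times\mathbb R^3)\text{ and }\Xi(u,0)=0.$$
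The finitely many terms with $j\le q$, $j\ne p$, are given by $x^{N_j}V_j/\psi_j$. The remaining terms add up to $t^{q+1}\phi(u,t,w)$ on the box, where $\phi$ can be taken smooth with compact support. They are given by $v_1^{q+1}\phi(u,v_1,v_2/v_1)$, extended by zero on $v_1=0$. This function is $\mathcal C^q$, because its derivatives of order $i$ are $O(|v_1|^{q+1-i})$. The claim follows.

Take a smooth function $\chi(u)$ with compact support in $O$ and equal to $1$ near $u_p$. Put $U=\chi\cdot(z-\Xi)$ and $V=\chi V_p$. By (5.2), $\psi_pU=x^{N_p}V$ on $X$. By Lemma 5.2(ii), $f=G^{(p)}U$ satisfies the $k$-point criterion of order $q$ for every $k$.

Suppose that $f$ has an extension $F\in\mathcal C^p(\mathbb R^6)$. Let $u\in Y_p$ be close to $u_p$, with $x>0$ and $\psi_i(u)\ne0$ for all $i\ne p$. The $\mathcal C^p$ function
$$L(v,z)=F\big(u,v,z+\Xi(u,v)\big)-G^{(p)}(u)\,z$$
vanishes at the points $(t,tw,t\theta,\zeta_p)$. If $\partial_zL(0,0)\neq0$, the implicit function theorem gives a $\mathcal C^p$ function $\Theta$ such that $\zeta_p=\Theta(t,tw,t\theta)$ for small $t\geq0$. Comparing coefficients of $t^p$ shows that $\theta_p(u,w)$ is a polynomial in $w$ and $\theta(u,w)$. But $\theta(u,\cdot)$ is a polynomial, because $\psi_p(u)=0$, while $\theta_p(u,\cdot)$ has infinitely many nonzero coefficients. This contradiction shows that $\partial_zL(0,0)=0$, that is,
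$$\partial_zF(u,0,0)=G^{(p)}(u).$$
Only countably many points $u$ were excluded, so by continuity this equality holds on $Y_p\cap\{x>0\}$ near $u_p$. Its left side is a $\mathcal C^{p-1}$ function of $u$, and $p-1\ge3$. This contradicts (5.1). $\square$

**Final Remarks 5.3.** (1) By Theorem 1.2(2), the loss of differentiability in Theorem 1.1(1) cannot be removed, or bounded in terms of $n$ and $p$, however many points the criterion uses. The passage to the modified bundle of [F] and [BMP3] is thus necessary even for subanalytic sets.

(2) We have not determined the best constant $C$ in Theorem 1.2(1). Nor do we know in which dimensions the loss is linear for a general polynomially bounded structure, since Section 4 uses analyticity.

## References

[BCM] E. Bierstone, J.-B. Campesato and P. D. Milman, *$\mathcal C^m$ solutions of semialgebraic or definable equations*, Adv. Math. 385 (2021), 107777.

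[BM] E. Bierstone and P. D. Milman, *Semianalytic and subanalytic sets*, Publ. Math. IHÉS 67 (1988), 5–42.

[BMP1] E. Bierstone, P. D. Milman and W. Pawłucki, *Composite differentiable functions*, Duke Math. J. 83 (1996), 607–620.

[BMP2] E. Bierstone, P. D. Milman and W. Pawłucki, *Differentiable functions defined in closed sets. A problem of Whitney*, Invent. Math. 151 (2003), 329–352. Numbering as in arXiv:math/0111213.

[BMP3] E. Bierstone, P. D. Milman and W. Pawłucki, *Higher-order tangents and Fefferman's paper on Whitney's extension problem*, Ann. of Math. 164 (2006), 361–370.

[CZ] A. P. Calderón and A. Zygmund, *Local properties of solutions of elliptic partial differential equations*, Studia Math. 20 (1961), 171–225.

[DM] L. van den Dries and C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996), 497–540.

[F] C. Fefferman, *Whitney's extension problem for $C^m$*, Ann. of Math. 164 (2006), 313–359.

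[Ga] A. M. Gabrielov, *Formal relations between analytic functions*, Funct. Anal. Appl. 5 (1971), 318–319.

[Gl] G. Glaeser, *Étude de quelques algèbres tayloriennes*, J. Analyse Math. 6 (1958), 1–124.

[I] S. Izumi, *Restrictions of smooth functions to a closed subset*, Ann. Inst. Fourier 54 (2004), 1811–1826.

[K] T. Kaiser, *Global complexification of real analytic globally subanalytic functions*, Israel J. Math. 213 (2016).

[KP] K. Kurdyka and W. Pawłucki, *Subanalytic version of Whitney's extension theorem*, Studia Math. 124 (1997), 269–280.

[LGR] O. Le Gal and J.-P. Rolin, *An o-minimal structure which does not admit $C^\infty$ cellular decomposition*, Ann. Inst. Fourier 59 (2009), 543–562.

[LR] J.-M. Lion and J.-P. Rolin, *Théorème de préparation pour les fonctions logarithmico-exponentielles*, Ann. Inst. Fourier 47 (1997), 859–884.

[M] C. Miller, *Exponentiation is hard to avoid*, Proc. Amer. Math. Soc. 122 (1994), 257–259.

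[O] H. W. Oliver, *The exact Peano derivative*, Trans. Amer. Math. Soc. 76 (1954), 444–456.

[P1] W. Pawłucki, *Le théorème de Puiseux pour une application sous-analytique*, Bull. Polish Acad. Sci. Math. 32 (1984), 555–560.

[P2] W. Pawłucki, *On relations among analytic functions and geometry of subanalytic sets*, Bull. Polish Acad. Sci. Math. 37 (1989), 117–125.

[S] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton Univ. Press, 1970.

[W] H. Whitney, *Differentiable functions defined in closed sets. I*, Trans. Amer. Math. Soc. 36 (1934), 369–387.
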